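# Invariant R-matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the R-matrices acting in the tensor square of an arbitrary irreducible representation of an arbitrary simple Lie algebra, under the usual assumptions of factorized scattering. Each of them is either the rational R-matrix of the Yangian of a possibly larger simple Lie algebra, or the Temperley–Lieb R-matrix. No classical limit and no ansatz for the dependence on the spectral parameter is assumed. Trigonometric solutions of higher rank are excluded by means of property (T).

**Contents.** 1 Introduction. 2 Hermitian braidings. 3 Yang–Baxter relation with spectral parameter. A Appendix.

## 1 Introduction

The aim of this paper is to determine all factorized S-matrices whose particles form one irreducible multiplet of a simple Lie algebra.

Let $\mathfrak g$ be a complex simple Lie algebra and $G$ the corresponding simply connected compact group. Let $V$ be an irreducible unitary representation of dimension $N>1$, with highest weight $\lambda$ and unit highest vector $\xi$. We write $P$ for the permutation of two tensor factors. Lower indices show the factors in which an operator acts or a trace is taken. An operator is *invariant* if it commutes with $G$. By Schur's lemma, both partial traces of an invariant operator on $V\otimes V$ are scalars.

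We consider invariant operators $R(u)\in{\rm End}(V\otimes V)$, holomorphic near $u=0$, which satisfy the Yang–Baxter equation
$$R_{12}(u)\,R_{23}(u+v)\,R_{12}(v)=R_{23}(v)\,R_{12}(u+v)\,R_{23}(u) \tag{1.1}$$
and the following conditions.

- **(R)** Regularity: $R(0)=1$.
- **(U)** Unitarity: $R(u)^*=R(\bar u)$.
- **(P)** Parity: $PR(u)P=R(u)$.
- **(N)** Nondegeneracy: if ${\rm tr}_1(Z_1R(u))=0$ for all $u$, then $Z=0$.

The scalar factor is always fixed by $R(u)\,\xi\otimes\xi=\xi\otimes\xi$. Then (1.1) at $v=-u$ gives $R(u)R(-u)=1$, so (U) says that $R(i\theta)$ is unitary for real $\theta$. Condition (P) holds automatically when $V\otimes V$ is multiplicity free. Condition (N) is a weak form of crossing symmetry, which makes the map $Z\mapsto{\rm tr}_1(Z_1R(u))$ invertible for generic $u$.

Two families of solutions are known. For $so(d)$ the first family begins with the vector R-matrix [1] and the spinorial R-matrix [2]. Chicherin, Derkachov and Isaev [3] verified (1.1) directly for the spinorial one. They arranged these solutions in a hierarchy and found a constraint on the representations by which it can be continued.

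The general mechanism is due to Drinfeld [4] (see also [5, 6]). The Yangian $Y(\mathfrak g)$ has generators $X$ and $J(X)$, $X\in\mathfrak g$, with
$$\Delta J(X)=J(X)_1+J(X)_2+\tfrac12[X_1,\Omega],$$
where $\Omega\in\mathfrak g\otimes\mathfrak g$ is the Casimir tensor. Suppose that $V$ becomes a $Y(\mathfrak g)$-module on putting $J=0$. Then the linear equation
$$R(u)\left(uX_1+\tfrac12[X_1,\Omega]\right)=\left(uX_2+\tfrac12[X_1,\Omega]\right)R(u),\qquad X\in\mathfrak g, \tag{1.2}$$
has a unique normalized invariant solution. This solution is rational and satisfies (1.1). The modules in question are the following (see the Appendix):
$$\begin{array}{l}V(s\omega_i),\ s\ge1,\ \text{where }\alpha_i\text{ has coefficient 1 in the highest root;}\\ \text{the spinor module of }B_n\text{ and the fundamental modules of }C_n;\\ \text{the module }\mathbf{26}\text{ of }F_4\text{ and the module }\mathbf 7\text{ of }G_2.\end{array} \tag{1.3}$$

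The second family exists when $V$ is self-dual and $N\ge3$. The projector $P_0$ onto the invariant line in $V\otimes V$ then generates a Temperley–Lieb algebra, and one has the solution (see [7])
$$R(u)=1-P_0+\frac{\sinh(\eta+u)}{\sinh(\eta-u)}\,P_0,\qquad 2\cosh\eta=N. \tag{1.4}$$
Both families satisfy all four conditions.

It has remained open whether there are other solutions. The classification results of Belavin and Drinfeld [8, 4] concern the classical equation and its quantizations, and (1.4) has no classical limit. For $sl(2)$, Kennedy [9] and Batchelor and Yung [10] settled the question by computer for spins up to $27/2$ (see also [11]). Bytsko [12] obtained restrictions valid for every spin. Our main result treats all $\mathfrak g$ and all $V$.

**Theorem 1.** *Let $R(u)$ be an invariant solution of (1.1) satisfying (R), (U), (P) and (N). After a real rescaling of $u$, one of the following holds.*

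*(a) There is a simple Lie algebra $\hat{\mathfrak g}$, with $\mathfrak g\subset\hat{\mathfrak g}\subset sl(V)$, such that $V$ is one of the $\hat{\mathfrak g}$-modules (1.3) and $R(u)$ is the Yangian R-matrix (1.2) of $\hat{\mathfrak g}$.*

*(b) $V$ is self-dual, $N\ge3$, and $R(u)$ is given by (1.4).*

*If $R(u)$ is rational and nonconstant, then (a) holds without assuming (N).*

The inclusions $\mathfrak g\subset\hat{\mathfrak g}$ of irreducible linear Lie algebras were listed by Dynkin [13], so the answer is explicit for every $V$. There are no elliptic solutions, and (1.4) is the only trigonometric one. Every other solution has Yangian symmetry.

In particular the theorem shows where the hierarchy of [3] ends on irreducible representations. For $\hat{\mathfrak g}=so(d)$, $d\ge5$, case (a) consists of the symmetric traceless tensors, the spinor for odd $d$, and the Cartan powers of a half-spinor for even $d$.

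Condition (P) cannot be omitted. We do not know whether (N) is automatic for nonconstant solutions. Both points are discussed at the end of Section 3.

We first establish three properties which need only elementary arguments.

**Proposition 1.** *(i) The only $G$-stable unital subalgebras of ${\rm End}\,V$ are $\mathbb C$ and ${\rm End}\,V$.*

*(ii) If $R$ is invariant and satisfies (U), then the Lie algebra*
$$\hat{\mathfrak g}=\{X\in sl(V):\ [R(u),X_1+X_2]=0\ \text{for all }u\} \tag{1.5}$$
*is simple.*

**Proof.** (i) The radical of such a subalgebra maps $V$ onto a proper $G$-stable subspace, so it is zero. The central idempotents are fixed by the connected group $G$, so they are scalars. Thus $V=V'\otimes V''$ and the subalgebra is ${\rm End}\,V'$.

Derivations of a matrix algebra are inner. Hence $\mathfrak g$ acts by $X'\otimes1+1\otimes X''$, where $V'$ and $V''$ are irreducible $\mathfrak g$-modules. If both had dimension greater than one, $\Omega$ would give a nonzero traceless invariant operator on $V'\otimes V''=V$, which is impossible.

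(ii) The algebra $\hat{\mathfrak g}$ is closed under adjoints and acts irreducibly, so it is semisimple. A proper nonzero ideal would generate a subalgebra forbidden by (i). ∎

Next we restrict (1.1) to a weight space, as was done for $sl(2)$ in [5, 12]. Fix a weight $\mu\ne2\lambda$ and let $M\subset V\otimes V$ be the space of highest vectors of weight $\mu$. For $m\in M$ write
$$m=\xi\otimes w(m)+\dots,$$
where the omitted terms have lower weight in the first factor. The map $w$ is injective, by the standard property of highest vectors in a tensor product.

Define isometries $\iota,\iota':M\to V^{\otimes3}$ by $\iota m=m\otimes\xi$ and $\iota'm=\xi\otimes m$. Then
$$\iota M\cap\iota'M=0,\qquad Q:=\iota'^*\iota=P\,w^*w. \tag{1.6}$$
Indeed, $m\otimes\xi=\xi\otimes m'\ne0$ would give $m=\xi\otimes w(m)$ with $w(m)$ a highest vector, whence $\mu=2\lambda$. The second formula is the identity $\langle\xi\otimes m',m\otimes\xi\rangle=\langle w(Pm'),w(m)\rangle$.

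**Proposition 2.** *Let $R$ be a nonconstant invariant solution satisfying (R) and (U). Then there is a unit highest vector $m\in V\otimes V$ such that $a=|\langle\xi\otimes m,m\otimes\xi\rangle|\le\frac12$ and $R(u)m=r(u)m$, where*
$$r(u)=e^{cu}\ \ (a=0),\qquad r(u)=\frac{\sinh(\eta+cu)}{\sinh(\eta-cu)}\ \ \Big(\frac1a=2\cosh\eta>2\Big),\qquad r(u)=\frac{1+cu}{1-cu}\ \ \Big(a=\frac12\Big) \tag{1.7}$$
*for some real $c\ne0$.*

**Proof.** Let $\mu$ be a maximal weight on which $R\not\equiv1$. On this weight space $R(u)-1$ vanishes on the images of the lowering operators. So it reduces to an operator $E(u)\in{\rm End}\,M$. On the weight $\lambda+\mu$ of $V^{\otimes3}$ we have $R_{12}=1+\iota E\iota^*$ and $R_{23}=1+\iota'E\iota'^*$. By (1.6), equation (1.1) splits into blocks, three of which are
$$\begin{aligned}E(u+v)&=E(u)+E(v)+E(u)E(v)+E(u)Q^*E(u+v)QE(v),\\ E(u+v)&=E(u)+E(v)+E(v)E(u)+E(v)QE(u+v)Q^*E(u),\\ E(u+v)QE(v)&=E(v)QE(u+v).\end{aligned}$$
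Put $H=E'(0)$ and differentiate at $v=0$. This gives $EQH=HQE$ and
$$E'=H+EH+E\,Q^*HQ\,E=H+HE+E\,QHQ^*E. \tag{1.8}$$
For real $u$ the operator $E$ is Hermitian, so (1.8) shows that $EH$ is Hermitian. Hence $[E,H]=0$. It also follows from (1.8) that $E$ vanishes on $\ker H$. In particular $H\ne0$.

Replace $M$ by the range of $H$, and $Q$ by its compression to that range. Now $Q$ commutes with $H^{-1}E=u+\frac12u^2H+\dots$, and hence with $H$. Comparing the two expressions in (1.8), we see that $Q$ is normal.

Let $m$ be a common unit eigenvector of $Q$ and $H$, with $Hm=hm$. The eigenvalue of $Q$ has modulus $a$, and
$$a\le\|w(m)\|\,\|w(Pm)\|\le\tfrac12,$$
because $\xi\otimes w(m)$ and $w(Pm)\otimes\xi$ are orthogonal components of $m$. By (1.8), $R(u)m=r(u)m$, where $r'=h\left(r+a^2(r-1)^2\right)$ and $r(0)=1$. The solutions of this equation are (1.7). ∎

**Proposition 3.** *Let $B$ be an invariant Hermitian operator on $V\otimes V$ with $B^2=1$ and*
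$$B_{12}B_{23}B_{12}=B_{23}B_{12}B_{23}. \tag{1.9}$$
*Then $B=\pm1$ or $B=\pm P$.*

**Proof.** For $g\in G$ put $h(g)={\rm tr}_1(g_1B)$. The group $G$ spans ${\rm End}\,V$. So if all $h(g)$ are scalars, then $B$ acts in the first factor only and is a scalar. Suppose this is not the case.

Multiply (1.9) by $g_1g_2$ and take the trace over the first two factors:
$$({\rm tr}\,g)\,h(g)={\rm tr}_1\big(g_1B\,h(g)_1B\big).$$
This linear equation for $h(g)$ is satisfied by scalars, and hence by the traceless part of $h(g)$. Choose a subgroup $g=e^{\epsilon X}$ on which that part is not identically zero, and let $Y$ be its first nonzero Taylor coefficient. Then $NY={\rm tr}_1(BY_1B)$.

The operators $BY_1B$ and $Y_2$ have the same Hilbert–Schmidt norm, and the last equation says that their inner product is the square of this norm. So $BY_1B=Y_2$. The operators $Y$ with this property form a $G$-stable subalgebra, which is ${\rm End}\,V$ by Proposition 1. Therefore $PB$ acts in the second factor only, and is a scalar. ∎

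The main difficulty lies in the Hermitian solutions of (1.9) which are not involutions. They are treated in Section 2. In Section 3 we show that $R(u)$ has such a limit at infinity, and deduce Theorem 1.

## 2 Hermitian braidings

Throughout this Section $B$ is an invertible invariant Hermitian solution of (1.9) which fixes $\xi\otimes\xi$ and satisfies
$${\rm tr}_1(B\,Y_2\,B^{-1})=({\rm tr}\,Y)\,1,\qquad Y\in{\rm End}\,V. \tag{2.1}$$
Let $\mathcal N$ be the algebra of invariant operators $A$ on $V\otimes V$ such that both $A$ and $A^*$ satisfy
$$A_{12}B_{23}B_{12}=B_{23}B_{12}A_{23}. \tag{2.2}$$
It contains $B$.

**Theorem 2.** *One of the following holds.*

*(a) $B=P$.*

*(b) $V$ is self-dual, $N\ge3$, and $\mathcal N$ is spanned by $1$ and $P_0$.*

*(c) $\mathfrak g=sl(n)$ with $n\ge3$, and $V$ can be identified with the space of traceless $n\times n$ matrices so that the kernel of $x\otimes y\mapsto xy-\frac1n{\rm tr}(xy)$ is the orthogonal complement of an eigenspace of $B$. In this case $PBP\ne B$.*

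We shall show that $B$ comes from a quantum group with real $q$. This quantum group is a priori unrelated to $G$, and $N$ is the *quantum* dimension of one of its modules. The action of $G$ will force its rank to be one unless $q=1$.

### 2.1 The tensor category

Equation (2.1) says that the partial transposes of $B$ and $B^{-1}$, obtained by rotating these operators through a right angle, are mutually inverse. One-sided inverses of matrices are two-sided, and we may also take adjoints. Hence
$${\rm tr}_1(B^{\pm1}Y_2B^{\mp1})={\rm tr}_2(B^{\pm1}Y_1B^{\mp1})=({\rm tr}\,Y)\,1.$$
These are the second Reidemeister moves for oppositely oriented strands. Also ${\rm tr}_1B={\rm tr}_2B$ is a scalar. So $B$, together with the standard pairings and copairings of $V$ and $\bar V$, represents the category of framed oriented tangles [14].

For any words $U,W$ in $V,\bar V$ we obtain an invariant braiding $\sigma_{U,W}:U\otimes W\to W\otimes U$, with $\sigma_{V,V}=B$. It satisfies
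$$\sigma_{U,W}^*=\sigma_{W,U}. \tag{2.3}$$
It suffices to check this for single letters. The operator $\sigma_{\bar V,\bar V}$ is the rotation of $B$ through $\pi$. The operators $\sigma_{V,\bar V}$ and $\sigma_{\bar V,V}$ are the rotations of $B^{-1}$ through right angles in opposite directions. Taking the adjoint reverses the direction of a rotation, which gives (2.3).

Call an invariant map $f:U\to U'$ between words a *morphism* if
$$(f\otimes1)\,\sigma_{V,U}=\sigma_{V,U'}(1\otimes f),\qquad(1\otimes f)\,\sigma_{U,V}=\sigma_{U',V}(f\otimes1).$$
By duality the same relations then hold with $\bar V$ in place of $V$. Morphisms are closed under composition, tensor product and adjoint. They include all braidings and pairings.

Adding subobjects and direct sums, we obtain a rigid braided C\*-tensor category $\mathcal C$ whose objects are unitary $G$-modules. The object $V$ is simple, and ${\rm End}_{\mathcal C}(V\otimes V)=\mathcal N$. Since the pairings are the standard ones, the categorical dimension of an object equals its dimension as a vector space.

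We write the polar decomposition of the braiding as
$$\sigma_{U,W}=c_{U,W}\,e^{t_{U,W}}, \tag{2.4}$$
with $c$ unitary and $t$ Hermitian. Both are natural morphisms, and $c_{W,U}c_{U,W}=1$ by (2.3).

### 2.2 Knizhnik–Zamolodchikov equations

This Subsection and the next give a converse to the Drinfeld–Kohno construction. Over formal power series such a converse is due to Drinfeld [15]. Here there is no small parameter, and we use positivity instead.

Fix objects $U_1,\dots,U_n$, where $n=3$ or $4$. The braiding defines a local system $\mathcal L$ on $\{z\in\mathbb C^n:z_i\ne z_j\}$. Its fibre over the real chamber $z_{i_1}<\dots<z_{i_n}$ is $U_{i_1}\otimes\dots\otimes U_{i_n}$, and a positive half-turn of two neighbouring points acts by $\sigma$.

Let $I$ be a set of points forming an interval in the chamber. By (2.3), the full twist of these points is $\Delta_I^*\Delta_I$, where $\Delta_I$ is the half twist. It is therefore positive, and we write it as $e^{2t_I}$ with $t_I$ Hermitian. If $I$ is the union of adjacent intervals $I'$ and $I''$, then
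$$t_I=t_{I'}+t_{I''}+t_{U_{I'},U_{I''}}, \tag{2.5}$$
where $U_{I'}$ and $U_{I''}$ are the corresponding tensor products. The three terms commute.

**Proposition 4.** *The local system $\mathcal L$ is the sheaf of solutions of a flat system*
$$dF=\frac1{\pi i}\sum_{i<j}A_{ij}\,d\log(z_i-z_j)\;F \tag{2.6}$$
*with constant $A_{ij}\in{\rm End}\,\mathcal W$, such that every $A_I=\sum_{i<j\in I}A_{ij}$ is diagonalizable with real eigenvalues.*

*Every map between the local systems of two such equations is given by a constant matrix.*

*The space $\mathcal W$ has an inner product for which the evaluation maps $F(z):U_{i_1}\otimes\dots\otimes U_{i_n}\to\mathcal W$ are unitary at all real $z$.*

**Proof.** The twist of all $n$ points is central, so we may treat each of its eigenspaces separately. Let the eigenvalue be $e^{2\tau}$. After multiplication by $(z_1-z_2)^{-\tau/\pi i}$, the local system descends to the moduli space $M_{0,n+1}$.

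The boundary of $\overline M_{0,n+1}$ consists of divisors $D_I$, $2\le|I|<n$, on which the points of $I$ collide. The local monodromies are diagonalizable with positive eigenvalues. Let $\mathcal E$ be the Deligne extension [16] whose residues ${\rm Res}_I$ have purely imaginary eigenvalues. We claim that $\mathcal E$ is a trivial bundle.

*Chern classes.* We use the residue formulae [17, Appendix B]
$$c_1(\mathcal E)=-\sum_I{\rm tr}({\rm Res}_I)\,[D_I],\qquad 2\,{\rm ch}_2(\mathcal E)=\sum_{I,I'}{\rm tr}({\rm Res}_I{\rm Res}_{I'})\,D_I\cdot D_{I'}. \tag{2.7}$$
The class $c_1$ is both integral and imaginary, so it vanishes.

Let $n=4$. Near $D_I$ the connection is a direct sum of connections $\mathcal E_{I,\rho}$, indexed by the eigenvalues $\rho$ of ${\rm Res}_I$. By the first formula in (2.7), the degree of $\mathcal E_{I,\rho}$ on $D_I$ is
$$-\sum_{I'}{\rm tr}({\rm Res}_{I'}|\mathcal E_{I,\rho})\,D_I\cdot D_{I'}.$$
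This integer is imaginary, hence zero. Multiplying by $\rho$ and summing over $\rho$ and $I$ gives ${\rm ch}_2(\mathcal E)=0$.

*A real line.* Let $C$ be the projective line on which $z=z_1$ varies and $z_2<\dots<z_n$ are fixed real numbers. Trivialize the local system on the upper and lower half-planes, starting from the ray $z<z_2$. A section of $\mathcal E|_C$ vanishing at infinity becomes a pair of bounded holomorphic vector functions $f_\pm=O(1/z)$ on the two half-planes.

On each real interval between the singular points, the boundary values of $f_+$ and $f_-$ differ by a positive operator. Indeed, up to a positive scalar this operator is $(\sigma^*\sigma)^{\pm1}$, where $\sigma=\sigma_{U_1,U_2\otimes\dots\otimes U_k}$. On the other hand, Cauchy's theorem for $\langle f_-(\bar z),f_+(z)\rangle$ gives
$$\int_{\mathbb R}\langle f_-(x),f_+(x)\rangle\,dx=0.$$
Hence $f_\pm=0$. (This is the usual vanishing lemma for Riemann–Hilbert problems [18].) Since $\mathcal E|_C$ has degree zero, it is trivial. This proves the claim for $n=3$.

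*The surface.* For $n=4$ the same argument applies to a line $C'$ on which $z_4$ varies. The curves $C$ and $C'$ are fibres of two forgetful maps, and $C\cdot C'=1$. Triviality is an open condition. So on all fibres near $C$, both $\mathcal E(-C')$ and its Serre dual are sums of copies of $\mathcal O(-1)$. Therefore $H^0$ and $H^2$ of $\mathcal E(-C')$ vanish.

By Riemann–Roch,
$$\chi(\mathcal E(-C'))={\rm rk}\,\mathcal E\cdot\chi(\mathcal O(-C'))=0,$$
so $H^1$ vanishes too. Thus a frame of $\mathcal E|_{C'}$ extends to global sections of $\mathcal E$. Their determinant is a nonzero section of a line bundle with $c_1=0$, so it has no zeros. The claim is proved.

In a global frame the connection form is logarithmic on $\overline M_{0,n+1}$. It is therefore a constant combination of the forms $d\log(z_i-z_j)$. Restoring the factor $(z_1-z_2)^{\tau/\pi i}$ gives (2.6), and the condition on the residues becomes the condition on the $A_I$. Conversely, every system of this kind defines the same Deligne extension. The second assertion follows because that extension is functorial.

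Finally, (2.3) means that $\langle f(\bar z),f'(z)\rangle$ is a well-defined pairing of flat sections. It identifies $\mathcal L$ with the local system of $(F(\bar z)^*)^{-1}$, which solves (2.6) with coefficients $A_{ij}^*$. By the second assertion this identification is a constant matrix. That matrix is the required inner product. ∎

### 2.3 Reconstruction of a compact group

Let $K$ be a compact Lie group with Lie algebra $\mathfrak k$, and let $t\in\mathfrak k\otimes\mathfrak k$ be symmetric and $K$-invariant. We denote by $\mathcal D(K,t)$ the Drinfeld category [15]. It consists of the unitary representations of $K$, with the usual tensor product and with the associator given by (2.6) for $A_{ij}=t_{ij}$.

**Proposition 5.** *The category $\mathcal C$ is unitarily tensor equivalent to some $\mathcal D(K,t)$. The equivalence takes $t_{U,W}$ to the action of $t$, and $c_{U,W}$ to the permutation, up to the sign rule defined by a central element of $K$ of order at most two.*

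**Proof.** By a *bracketing* $b$ we mean an ordering of $1,\dots,n$ together with a complete system of brackets. It defines an asymptotic zone in a real chamber. The eigenvalues of $A_I/\pi i$ are imaginary, so there are no resonances. As in [15], in this zone
$$F(z)\sim F_b\prod_{I=I'I''}{\rm dist}(I',I'')^{\,t_{U_{I'},U_{I''}}/\pi i},\qquad A_IF_b=F_b\,t_I. \tag{2.8}$$
Here $I$ runs over the brackets of $b$, and $I',I''$ are its two halves. To see this, first write the asymptotics with the exponents $A_I-A_{I'}-A_{I''}$ on the left of $F_b$. Comparison of monodromies gives $e^{2A_I}F_b=F_be^{2t_I}$. Taking real logarithms and using (2.5) gives (2.8). The operators $F_b$ are unitary by Proposition 4.

For $n=3$ define
$$\Psi_{U_1,U_2,U_3}=F_{1(23)}^{-1}F_{(12)3}.$$
By Proposition 4, every map of local systems intertwines these operators. Apply this to the action of $G$, to the braidings of $U_1\otimes U_2\otimes U_3$ with $V$, and to products $f_1\otimes f_2\otimes f_3$ of morphisms. We find that $\Psi$ is a natural unitary morphism of $\mathcal C$. It is the identity when one of the objects is the unit.

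Two bracketings related by an elementary move can now be compared.

1. Suppose $b'$ is obtained from $b$ by exchanging the halves of a bracket. Then $F_{b'}^{-1}F_b$ is the corresponding $c$. Indeed, a half-turn multiplies (2.8) by $e^t$ and acts on the local system by $\sigma=ce^t$.
2. Suppose $n=4$ and $b'$ is obtained from $b$ by moving one bracket. Then $F_{b'}^{-1}F_b$ is the corresponding $\Psi$. Indeed, $b$ and $b'$ share a proper bracket $I$. The leading term of $F$ as the points of $I$ collide solves a three-point system of the kind in Proposition 4. Its variables are the three points of $I$ if $|I|=3$, and the three clusters if $|I|=2$. Its local system is that of the three objects being rebracketed. The uniqueness in Proposition 4 identifies its connection matrix with $\Psi$.

Thus every arrow in the pentagon and hexagon diagrams for $(\Psi,c)$ has the form $F_{b'}^{-1}F_b$, and these diagrams commute. We obtain a symmetric C\*-tensor category $\mathcal S$ with the same objects, morphisms and tensor product as $\mathcal C$.

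To check that $\mathcal S$ has conjugates we use the argument with the statistics parameter (cf. [19]). We suppress associators. For a simple object $U$, take an isometry $j:1\to\bar U\otimes U$ and put $\phi(x)=(j^*\otimes1)(1\otimes x)(j\otimes1)$. Then
$$\kappa:=\phi(c_{U,U})=((cj)^*\otimes1)(1\otimes j)$$
is a scalar. If $\kappa\ne0$, suitable multiples of $j$ and $cj$ solve the conjugate equations. If $\kappa=0$, then $\phi^k$ vanishes on every nontrivial permutation of $U^{\otimes k}$. The $k!$ permutations are then linearly independent. This contradicts $\dim{\rm End}(U^{\otimes k})\le(\dim U)^{2k}$.

The Doplicher–Roberts theorem [19] now identifies $\mathcal S$ with the representation category of a compact group $K$, with the stated sign rule. The group acts faithfully on the module corresponding to $V$, so it is a Lie group.

For $n=3$, formula (2.8) identifies $A_{ij}$ with the morphism $t_{ij}$ of $\mathcal S$. Together with (2.5) it gives $t_{U_1\otimes U_2,U_3}=t_{13}+t_{23}$. So the natural operator $t$ is primitive in each argument, and comes from $\mathfrak k_{\mathbb C}\otimes\mathfrak k_{\mathbb C}$. It is symmetric and invariant, and it is real because it is Hermitian.

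Finally, identify both bracketed products with $\mathcal W$ by the maps $F_b$. The associator $\Psi$ becomes the identity. The original trivial associator of $\mathcal C$ becomes $F_{1(23)}F_{(12)3}^{-1}$, which is the connection matrix of (2.6). ∎

### 2.4 Reduction to a simple group

Let $V_K$ be the irreducible $K$-module corresponding to $V$. Let $\bar K$ be the image of $K$ in $PU(V_K)$, and let $L$ be the identity component of $\bar K$. The subcategory $\mathcal C_0$ generated by $V\otimes\bar V$ is $\mathcal D(\bar K,t)$, and the sign rule is trivial on it.

**Proposition 6.** *The inclusion $\mathcal C_0\subset{\rm Rep}\,G$ factors through a unitary tensor functor*
$$\mathcal F:\mathcal D(L,t)\to{\rm Rep}\,G$$
*which takes categorical dimensions to ordinary dimensions. The group $L$ is either trivial or simple of adjoint type.*

**Proof.** Let $O\in\mathcal C_0$ be the algebra of functions on the finite group $\Gamma=\bar K/L$. The tensor $t$ vanishes on it. So $O$ is a commutative algebra in $\mathcal C_0$ with trivial monodromy, and its modules form the tensor category $\mathcal D(L,t)$. Restriction to $L$ corresponds to $W\mapsto O\otimes W$. This is the usual de-equivariantization [20].

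Since $O\otimes O\cong O^{\oplus|\Gamma|}$, the character of the $G$-module $O$ satisfies $\chi^2=|\Gamma|\chi$. It is therefore constant, and $G$ acts trivially on $O$. By Schur's lemma,
$$\sigma_{O,V}(x\otimes y)=y\otimes sx,\qquad\sigma_{O,\bar V}(x\otimes y)=y\otimes s'x$$
for some operators $s,s'$ on $O$. Naturality with respect to $1\to V\otimes\bar V$ gives $s's=1$. Hence $\sigma_{O,W}$ is the ordinary permutation for every $W\in\mathcal C_0$.

It follows that the vector space $O$ is an ordinary commutative C\*-algebra. Its modules in $\mathcal C_0$ are families of $G$-modules over its finite spectrum, with the fibrewise tensor product. Taking the fibre at one point defines $\mathcal F$. A unitary fibre functor cannot increase the dimension of an object. Since $\mathcal F$ preserves the dimensions of all tensor powers of $V\otimes\bar V$, it preserves those of their summands.

Let $L'\ne1$ be a closed connected normal subgroup of $L$. The $L'$-invariant part of the algebra object $V\otimes\bar V$ is a proper subalgebra. Its image under $\mathcal F$ is a proper $G$-stable subalgebra of ${\rm End}\,V$, which is $\mathbb C$ by Proposition 1. Thus $L'$ acts projectively irreducibly on $V_K$. Consequently $L$ has no central torus, at most one simple factor, and trivial centre. ∎

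It follows that $t_{V,V}$ is the sum of a scalar and a real multiple of the Casimir tensor of $L$. Suppose the second term is zero. Then $B^2$ is a scalar, which equals $1$ by our normalization. Proposition 3 gives $B=P$, because $B=1$ violates (2.1). This is case (a) of Theorem 2.

From now on we assume that the second term is nonzero.

### 2.5 Property (T)

We use two known theorems.

- **Drinfeld, Kazhdan–Lusztig** (see [21] for the unitary form). If $t$ is a nonzero real multiple of the Casimir tensor, then $\mathcal D(L,t)$ is unitarily tensor equivalent to ${\rm Rep}\,L_q$ for some $0<q<1$.
- **Arano** [22]. If ${\rm rank}\,L\ge2$ and $0<q<1$, then ${\rm Rep}\,L_q$ has property (T). The property passes to subcategories of finite index [23], and hence from the simply connected group to the adjoint one. If a compact quantum group of Kac type has a representation category with property (T), then its discrete dual has property (T) [23, 24]. In particular, the counit is isolated among the \*-characters of its function algebra.

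**Proposition 7.** *We have $L=SO(3)$, and $V_K$ has spin $\frac12$ or $1$.*

**Proof.** By Tannaka–Krein duality, $\mathcal F$ defines a compact quantum group with representation category ${\rm Rep}\,L_q$. It is of Kac type because $\mathcal F$ preserves dimensions. Every $g\in G$ is a unitary tensor automorphism of the underlying fibre functor, so it gives a \*-character of the function algebra. These characters tend to the counit as $g\to1$. They differ from the counit for noncentral $g$, since such $g$ act nontrivially on $V\otimes\bar V$. Therefore $L$ has rank one.

The group $SO(3)$ has no outer automorphisms and acts projectively irreducibly on $V_K$, so $\bar K=L$. Let $V_K$ have spin $j$, and let $U_k\in\mathcal C_0$ be the object of integer spin $k$. Then $V\otimes\bar V=U_0\oplus\dots\oplus U_{2j}$. Since $V$ is irreducible under $G$,
$$U_k^G=0,\qquad1\le k\le2j. \tag{2.9}$$

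The object $U_0\oplus U_1$ is the product of the spin $\frac12$ module of $SU_q(2)$ with its dual. As a vector space it is therefore a C\*-algebra $\mathfrak a$, on which $G$ acts by automorphisms. Its dimension is $(q+q^{-1})^2>4$. Its centre is fixed by the connected group $G$, and so is $\mathbb C$ by (2.9). Thus $\mathfrak a={\rm End}\,\mathbb C^n$ with $n\ge3$.

Now $\mathfrak a^{\otimes3}=5U_0\oplus9U_1\oplus5U_2\oplus U_3$. If $j\ge\frac32$, then by (2.9) its $G$-invariant subspace has dimension $5$. But the six permutations of $(\mathbb C^n)^{\otimes3}$ are invariant and linearly independent. Hence $j\le1$. ∎

**End of the proof of Theorem 2.** Let $j=\frac12$. Then $N=q+q^{-1}>2$, and $V\otimes V$ is the sum of two nonisomorphic simple objects. One of them is invertible, so it is a $G$-invariant line. This is case (b).

Let $j=1$. Then $V\cong U_1\otimes\epsilon$, where $\epsilon$ is invertible and hence a trivial one-dimensional $G$-module. So the traceless part $U_1=sl(n)$ of $\mathfrak a$ is irreducible under $G$. It contains $\mathfrak g$, and therefore $\mathfrak g=sl(n)$.

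The braiding of $\epsilon$ with $U_1$ is a multiple of the permutation. Thus the decomposition of $V\otimes V$ into spins $0,1,2$ agrees with that of $U_1\otimes U_1$. The three summands are distinct eigenspaces of $B$, because $t$ separates them. The multiplication in $\mathfrak a$ gives the nonzero morphism
$$U_1\otimes U_1\to U_1,\qquad x\otimes y\mapsto xy-\tfrac1n{\rm tr}(xy),$$
whose kernel is the orthogonal complement of the spin $1$ summand. In terms of matrix units, this kernel contains $e_{12}\otimes e_{31}$ but not $e_{31}\otimes e_{12}$. So $PBP\ne B$, and we are in case (c). ∎

## 3 Yang–Baxter relation with spectral parameter

In this Section $R(u)$ is a nonconstant invariant solution of (1.1) satisfying (R) and (U). Note that the constant solution $R=1$ violates (N). We first continue $R(u)$ to infinity, then apply Theorem 2 to its limit, and finally recover $R(u)$ from that limit.

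### 3.1 Addition theorem

As in [8], the analytic continuation comes from an algebraic addition theorem.

**Proposition 8.** *The entries of $R(u)$ are rational functions of $u$ and of finitely many exponentials $e^{c_ju}$ with real $c_j$.*

**Proof.** For $A,A'\in{\rm End}(V\otimes V)$ consider the linear equations for $Z$
$$A_{12}Z_{23}A'_{12}=A'_{23}Z_{12}A_{23},\qquad\langle\xi\otimes\xi,Z\,\xi\otimes\xi\rangle=1.$$
At $A=A'=1$ the only solution is $Z=1$. Choose a square subsystem which is nonsingular there. Cramer's rule gives a rational map $Z=A\star A'$, regular at $(1,1)$, such that
$$R(u+v)=R(u)\star R(v) \tag{3.1}$$
for small $u$ and $v$.

Let $\mathcal Y$ be the Zariski closure of the germ $R(u)$. It is irreducible. By (U) it is defined over $\mathbb R$, with the Hermitian matrices as real points. By (3.1) and density, $\star$ is a commutative birational group law on $\mathcal Y$, defined over $\mathbb R$, with inverse $A\mapsto A^{-1}$. Weil's theorem [25] gives a connected commutative real algebraic group $\mathcal A$ and a birational map $\rho:\mathcal A\dashrightarrow\mathcal Y$ with $\rho(x+y)=\rho(x)\star\rho(y)$.

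For small $u\ne0$ the point $R(u)$ lies in the open set where $\rho$ is an isomorphism. By (3.1), $\rho^{-1}(R(u))=\exp(u\zeta)$ for some real $\zeta\in{\rm Lie}\,\mathcal A$. For a small fixed $\epsilon\ne0$ we have
$$\rho(x)=\rho(x+\exp\epsilon\zeta)\star R(-\epsilon).$$
So $\rho$ is regular at $0$, and $\rho(0)=1$.

Now take any real $\zeta'\ne0$ in ${\rm Lie}\,\mathcal A$. By density, $\rho(\exp u\zeta')$ is a normalized invariant solution of (1.1) satisfying (R) and (U). It is nonconstant, for otherwise the birational map $\rho$ would be invariant under translation by $\exp u\zeta'$. None of the functions (1.7) takes the value $1$ at a real $u\ne0$. Hence $\exp u\zeta'$ is not periodic. Thus the Lie group $\mathcal A(\mathbb R)^0$ contains no circle, and is a vector space.

By Chevalley's theorem, $\mathcal A$ is an extension of an abelian variety by an affine group. The group $\mathcal A(\mathbb R)^0$ maps onto the identity component of the real points of that variety, which is a compact torus. The kernel has finitely many components, so it is a linear subspace. The torus, and with it the abelian variety, must therefore be trivial.

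So $\mathcal A$ is the product of a vector group and an algebraic torus. This torus is split, since it contains no circle. The proposition follows. ∎

### 3.2 The limit at infinity

**Proposition 9.** *If (P) holds, then $R(u)\to B^{\pm1}$ as $u\to\pm\infty$, where $B$ is an invertible invariant Hermitian solution of (1.9). Every $R(u)$ satisfies (2.2). If (N) also holds, then $B$ satisfies (2.1).*

**Proof.** By Proposition 8, every nonzero entry of $R(u)$ is asymptotic to a multiple of some $u^ke^{cu}$ as $u\to+\infty$. So it suffices for the existence of the limit to show that $R(u)$ is bounded.

Suppose not, and let $\mu$ be a maximal weight on which $R(u)$ is unbounded. On this weight space $R(u)$ is bounded on the images of the lowering operators. On the space $M$ of highest vectors,
$$R(u)=\varphi(u)\,(T+o(1)),\qquad\varphi(u)=u^ke^{cu}\to\infty,$$
where $T\ne0$ is Hermitian and commutes with $P$.

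On the weight $\lambda+\mu$ of $V^{\otimes3}$ we have $R_{12}/\varphi\to\iota T\iota^*$ and $R_{23}/\varphi\to\iota'T\iota'^*$. Put $v=u$ in (1.1) and divide by $\varphi(u)^2\varphi(2u)$. In the limit,
$$\iota\,TQ^*TQT\,\iota^*=\iota'\,TQTQ^*T\,\iota'^*.$$
By (1.6) both sides vanish. But the range of $T$ is $P$-stable and $w^*w$ is positive definite. So the compression of $Q=Pw^*w$ to this range is invertible, and $TQ^*TQT\ne0$. This contradiction proves that the limit $B$ exists.

The same argument applies to the solution $R(-u)=R(u)^{-1}$, so $B$ is invertible. Letting $v\to+\infty$ in (1.1) gives (2.2) for $A=R(u)$. Letting $u\to+\infty$ as well gives (1.9).

Rewrite (2.2) as
$$B_{23}^{-1}R_{12}(u)B_{23}=B_{12}R_{23}(u)B_{12}^{-1}.$$
Write $R(u)=\sum_iY_i\otimes Z_i$ with linearly independent $Z_i$, and take the trace over the first factor. The left side gives the scalar ${\rm tr}_1R(u)=\sum_i({\rm tr}\,Y_i)Z_i$. Comparing the coefficients of $Z_i$ gives (2.1) for $Y=Y_i$. By (N), these operators span ${\rm End}\,V$ as $u$ varies. ∎

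### 3.3 Proof of Theorem 1

Apply Theorem 2 to $B=R(+\infty)$. Case (c) is excluded by (P).

In case (b) we have $R(u)\in\mathcal N$, so $R(u)=1-P_0+r(u)P_0$. The vector $m$ of Proposition 2 is the invariant unit vector, for which $a=1/N$. Then (1.7) gives (1.4).

If $R(u)$ is rational, its two limits coincide and $B^2=1$. The operator $B$ fixes $\xi\otimes\xi$, and $B\ne1$ by (1.7). So Proposition 3 gives $B=P$ without the use of (N).

It remains to treat the case $B=P$. Let $\hat{\mathfrak g}$ be the simple Lie algebra (1.5), and let $\Omega$ now denote its Casimir tensor. Put $S(v)=PR(v)$ and number the tensor factors $0,1,2$. Equation (1.1) becomes
$$R_{12}(u)\,S_{02}(v+u)\,S_{01}(v)=S_{02}(v)\,S_{01}(v+u)\,R_{12}(u). \tag{3.2}$$
By Proposition 8, $S(v)$ is a rational function up to an exponentially small error as $v\to+\infty$. Hence
$$S(v)=1+\frac{s}{v}+\frac{s'}{v^2}+O(v^{-3}).$$
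The eigenvalue (1.7) must tend to an eigenvalue of $P$, so it is $(1+cu)/(1-cu)$. Its term of order $1/u$ is nonzero, while $s\,\xi\otimes\xi=0$. Thus $s$ is not a scalar.

At order $1/v$, equation (3.2) says that $R_{12}(u)$ commutes with $s_{01}+s_{02}$. So $s\in{\rm End}\,V\otimes(\hat{\mathfrak g}\oplus\mathbb C)$. The operator $s$ is symmetric, Hermitian and $\hat{\mathfrak g}$-invariant. It is therefore the sum of a scalar and $\gamma\Omega$, with real $\gamma\ne0$. We remove the scalar by multiplying $S$ by a scalar function.

At order $1/v^2$ we use the identity
$$\Omega_{02}\Omega_{01}=\tfrac12(\Omega_{01}+\Omega_{02})^2-\tfrac12\Omega_{01}^2-\tfrac12\Omega_{02}^2+\tfrac12[\Omega_{01},\Omega_{12}].$$
Functions of $\Omega_{01}+\Omega_{02}$ commute with $R_{12}$ and may be added or dropped. Project the factor $0$ equivariantly onto $\hat{\mathfrak g}$ and pair it with $X\in\hat{\mathfrak g}$. After the rescaling $u\to\gamma u$ we obtain
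$$R(u)\left(uX_1+J(X)_1+J(X)_2+\tfrac12[X_1,\Omega]\right)=\left(uX_2+J(X)_1+J(X)_2+\tfrac12[X_1,\Omega]\right)R(u). \tag{3.3}$$
Here $J(X)\in{\rm End}\,V$ is the corresponding component of $\gamma^{-2}s'-\frac12\Omega^2$.

Conjugate (3.3) by $P$ and add the result to (3.3). Since $[X_2,\Omega]=-[X_1,\Omega]$, we find that $J(X)_1+J(X)_2$ commutes with $R(u)$. These terms therefore cancel from (3.3), and what remains is (1.2) for $\hat{\mathfrak g}$. That equation determines $R(u)$, because at $u=\infty$ its only invariant solutions are the multiples of $P$.

Finally we show that $J=0$ defines a $Y(\hat{\mathfrak g})$-module on $V$. For $sl(2)$ this holds for every $V$. For the other simple Lie algebras, the only defining relations not evident at $J=0$ are [4, 26]
$$\sum_i[J(X_i),J(X_i')]=C(x),\qquad x=\sum_iX_i\wedge X_i'\in\ker(\Lambda^2\hat{\mathfrak g}\to\hat{\mathfrak g}). \tag{3.4}$$
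Here $C(x)\in U(\hat{\mathfrak g})$ is a cubic element which depends equivariantly on $x$.

Substitute $\frac12[X_1,\Omega]$ for $J(X)$ in the left side of (3.4). Compatibility of (3.4) with the coproduct says that the result is
$$\Delta C(x)-C(x)_1-C(x)_2.$$
Adding $uX_1$ or $uX_2$ to $J(X)$ does not change this result, because $\sum_i[X_i,X_i']=0$. So by (1.2), $R(u)$ commutes with $C(x)_1+C(x)_2$. By (1.5), $C(x)$ acts on $V$ as an element of $\hat{\mathfrak g}\oplus\mathbb C$.

The kernel in (3.4) contains neither the adjoint nor the trivial representation. Hence $C(x)$ acts by zero, and $V$ is a $Y(\hat{\mathfrak g})$-module with $J=0$. By the Appendix it belongs to the list (1.3). ∎

**Remark.** Case (c) of Theorem 2 does occur. Alternating tensor products of $\mathbb C^n$ and its dual represent the Temperley–Lieb algebra with $q+q^{-1}=n$, and the spin $1$ object becomes the adjoint module of $sl(n)$. The $U_q(sl(2))$-invariant spin $1$ R-matrices of Zamolodchikov–Fateev and Izergin–Korepin [27] thus give $sl(n)$-invariant solutions. They satisfy (R), (U) and (N), but not (P).

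Without (P) we have not shown that $R(u)$ has a limit, and we make no claim of completeness in that case. Condition (N) was used only to derive (2.1).

## A Appendix

Here we explain why (1.3) is the full list of irreducible $\mathfrak g$-modules which extend to $Y(\mathfrak g)$ with $J=0$. This follows from the known structure of the Kirillov–Reshetikhin modules $W(s\omega_i)$.

Their decomposition over $\mathfrak g$ is given by the fermionic formula [28], proved in [29]. It applies to Yangians by [30]. We need two of its consequences.

1. $W(s\omega_i)$ is irreducible over $\mathfrak g$ exactly in the cases (1.3).
2. $W(s\omega_i)$ has no component of highest weight $s\omega_i-\gamma$, where $\gamma\ne0$ is a sum of distinct simple roots. (For such $\gamma$ a vacancy number at an end of its support is negative.)

The adjoint module occurs once in ${\rm End}\,V(s\omega_i)$. So the compression of $J(X)$ to the top component of $W(s\omega_i)$ is a multiple of $X$. In the cases (1.3), a shift of the spectral parameter therefore gives $J=0$.

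Conversely, suppose $J=0$ on $V=V(\lambda)$, where $\lambda=\sum_k\lambda_k\omega_k$. At each node $k$, the $Y(sl(2))$-module generated by $\xi$ is irreducible over $sl(2)$. So the roots of the $k$-th Drinfeld polynomial form a string [26]. Hence $V$ is the irreducible subquotient of $\bigotimes_kW(\lambda_k\omega_k)$, with suitable spectral parameters, generated by the product $\xi=\bigotimes_k\xi_k$ of the highest vectors. On this tensor product,
$$J(X)=\sum_kJ(X)_k+\tfrac12\sum_{k<l}[X_k,\Omega_{kl}]. \tag{A.1}$$
Let $c_kX$ be the compression of $J(X)$ to the top component of the $k$-th factor. Applying (A.1) to $\xi$, with $X$ in the Cartan subalgebra, gives $\sum_kc_k\lambda_k\omega_k=0$. So all the compressions vanish.

Suppose that $\lambda$ is supported on at least two nodes. Choose two of them, $i$ and $j$, with no other between them. Let $\beta$ be the sum of the simple roots on the path from $i$ to $j$, and let $e_\beta$ and $f_\beta=e_\beta^*$ be the root vectors. By property 2, $J(f_\beta)\xi_k=0$ for all $k$. Then (A.1) gives
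$$J(f_\beta)\,\xi=\psi:=\tfrac12\sum_{k<l}[(f_\beta)_k,\Omega_{kl}]\,\xi,\qquad J(e_\beta)J(f_\beta)\,\xi=-\|\psi\|^2\,\xi.$$
The vector $\psi$ has a nonzero component along $f_{\beta-\alpha_j}\xi_i\otimes f_{\alpha_j}\xi_j$. So $J(e_\beta)J(f_\beta)\xi\ne0$ also in $V$, which contradicts $J=0$.

Thus $\lambda=s\omega_i$ and $V=W(s\omega_i)$. Property 1 gives the list (1.3).
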